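# Dominant morphisms between SL₂-character varieties of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the dominant morphisms between relative SL₂-character varieties of surfaces, in dimension at least four, for arbitrary boundary traces and in every characteristic. They are generated by homeomorphisms, sign changes, Frobenius, and four sporadic types of maps. We obtain the automorphism group of every such variety and their classification up to isomorphism. In characteristic zero, every dominant endomorphism is an automorphism.

## 1. Introduction

Let $K$ be an algebraically closed field of characteristic $p\ge0$. Let $\Sigma=\Sigma_{g,n}$ be a connected oriented surface of genus $g$ with $n$ punctures and complexity $\xi=3g-3+n\ge1$. Let $c_1,\dots,c_n$ be the peripheral loops. For $\tau\in K^n$ put
$$A(\Sigma,\tau)=K[t_\gamma:\gamma\in\pi_1\Sigma]\big/\big(t_1-2,\ t_\alpha t_\beta-t_{\alpha\beta}-t_{\alpha\beta^{-1}},\ t_{c_i}-\tau_i\big).$$
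Its spectrum $X(\Sigma,\tau)=X_{g,n}(\tau)$ is the relative character variety with boundary traces $\tau$. It has dimension $2\xi$.

Let $h:\Sigma\to\Sigma'$ be a homeomorphism, which may reverse orientation and permute punctures. Let $\chi:\pi_1\Sigma\to\{\pm1\}\subset K^\times$ be a homomorphism. If $\tau_i=\chi(c_i)\tau'_{h(i)}$ for all $i$, then $t_\gamma\mapsto\chi(\gamma)t_{h(\gamma)}$ defines an isomorphism $X(\Sigma',\tau')\to X(\Sigma,\tau)$. We call such isomorphisms *geometric*. If $p>0$, then $t_\gamma\mapsto t_\gamma^p$ defines the *Frobenius morphism* $X(\Sigma,\tau)\to X(\Sigma,\tau^p)$.

### Previous results

* Marché and Simon [MS] proved that for closed surfaces and $K=\mathbb C$ every automorphism is geometric.
* Kim [K] extended this to punctured surfaces with $(g,n)\ne(1,2)$, for automorphisms of the *total* character variety that fix every function $t_{c_i}$. These act on all fibres at once. Kim's theorem does not determine the automorphisms of a given fibre $X(\Sigma,\tau)$.
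* For $\xi=1$ the varieties are cubic surfaces, whose automorphisms were described by Èl'-Huti [E] and Cantat–Loray [CL]. Abboud [A] proved that dominant endomorphisms of the smooth ones are automorphisms in characteristic zero.

To my knowledge, for $\xi\ge2$ the automorphism groups of arbitrary fibres were not known, and dominant endomorphisms had not been classified even for closed surfaces.

### New results

Section 7 constructs the following dominant morphisms, where $u\in K$:
$$\begin{aligned}
E_1&:X_{0,5}(0,0,0,0,u)\to X_{1,2}(u,u), & E_2&:X_{0,6}(0,\dots,0)\to X_{2,0},\\
E_3&:X_{1,2}(u,-u)\to X_{0,5}(2,2,2,2,u^2-2), & E_4&:X_{2,0}\to X_{0,6}(0,\dots,0)\quad(p=2\text{ only}).
\end{aligned}$$

**Theorem A.** *Let $f:X(\Sigma',\tau')\to X(\Sigma,\tau)$ be a dominant morphism. Then $\xi(\Sigma')=\xi(\Sigma)$. If this number is at least $2$, then $f$ is a composition of geometric isomorphisms, Frobenius morphisms and morphisms $E_1,\dots,E_4$.*

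The group $G=H^1(\Sigma;\{\pm1\})\rtimes\mathrm{Mod}^\pm(\Sigma)$ acts on $K^n$ by signed permutations. Let $G_\tau$ be the stabilizer of $\tau$.

**Theorem B.** *Let $\xi(\Sigma)\ge2$. Every isomorphism $X(\Sigma',\tau')\to X(\Sigma,\tau)$ is geometric. Consequently:*

1. *The two varieties are isomorphic if and only if $\Sigma\cong\Sigma'$ and $\tau,\tau'$ differ by a permutation and an even number of sign changes.*
2. *For every $\tau$, the map $G_\tau\to\operatorname{Aut}X(\Sigma,\tau)$ is onto. It is injective except for $X_{2,0}$ and $X_{1,2}(u,u)$, where the hyperelliptic involution generates the kernel.*

**Corollary C.** *Let $\xi\ge2$. If $p=0$, every dominant endomorphism of $X(\Sigma,\tau)$ is a geometric automorphism. If $p>2$, it is a geometric isomorphism composed with an iterate of Frobenius.*

For $\xi\ge2$, Kim's theorem follows from the case of generic $\tau$ in Theorem B. The excluded surface $\Sigma_{1,2}$ is now covered.

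**Corollary D.** *Let $\xi\ge2$ and let $B$ be any integral domain. Every $B$-automorphism of the total character variety over $B$ that fixes all $t_{c_i}$ has the form $t_\gamma\mapsto\chi(\gamma)t_{h(\gamma)}$, where $h$ fixes each puncture and all $\chi(c_i)=1$.*

The hypothesis $\xi\ge2$ is needed in Theorem B and Corollary C. By the Fricke relations (3) below,
$$X_{1,1}(\tau)\cong X_{0,4}(0,0,0,\sqrt{2-\tau}),\tag{1}$$
and the Cayley cubic $X_{1,1}(2)$ has non-invertible dominant endomorphisms.

### Method and credit

From [MS] we take three ideas: valuations attached to measured laminations, domination through trees, and detecting disjointness by dimensions of subrings. The main new step applies the Borsuk–Ulam theorem to the sphere of quadratic differentials. It needs neither an inverse of $f$ nor faithfulness of the generic representation, which fails for special $\tau$. The result is an isomorphism of curve complexes, and an analysis of trace relations then determines $f$.

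The maps $E_1,E_2$ are known over $\mathbb C$ [DL, HL], and $E_3$ uses the Stokes coordinates of [FW]. What is new in Theorem A is that the list is complete.

## 2. Background

By (1) we may assume that no surface is $\Sigma_{1,1}$, so $2g+n\ge4$. Write $A=A(\Sigma,\tau)$. A *curve* is an isotopy class of non-contractible, non-peripheral simple loops. A *multicurve* $\Gamma$ is a possibly empty disjoint union of curves, with parallel copies allowed. Let $t_\Gamma$ be the product of the traces of its components. We use the following standard facts.

**(F1) Basis** [PS]. The $t_\Gamma$ form a basis of $A$. This holds even over $\mathbb Z[\tau_1,\dots,\tau_n]$ with indeterminate $\tau_i$. For loops in general position, the product of their traces is a sum over all smoothings of the crossings. Each smoothing contributes $\pm$ the product of the traces of its components.

**(F2) Laminations** [FLP, PH]. The space $ML$ of compactly supported measured laminations, including $0$, has projectivization $PML\cong S^{2\xi-1}$. The intersection pairing $i$ is continuous, and weighted curves are dense. The map $\lambda\mapsto(i(\lambda,\gamma))_{\gamma\text{ curve}}$ is a closed embedding.

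There is a finite set $\mathcal S$ of curves whose intersection numbers determine the Dehn–Thurston coordinates by rational piecewise linear formulas. Hence only $O(N^{2\xi})$ multicurves meet each curve of $\mathcal S$ at most $N$ times. Also, a lamination with integral intersection numbers is a weighted multicurve.

**(F3)** For every $\mu\in ML$ we have $\inf_{\gamma\text{ curve}} i(\mu,\gamma)=0$. Indeed, $i(\mu,\cdot)$ is Lipschitz in Dehn–Thurston coordinates [LS] and vanishes on the ray of $\mu$. If $\mu\neq0$, Dirichlet's theorem gives nonempty multicurves arbitrarily close to that ray.

**(F4) Quadratic differentials** [HM, G]. Fix a complex structure of finite type on $\Sigma$. Consider holomorphic quadratic differentials with at most simple poles at the punctures. Taking the vertical foliation, $q\mapsto\lambda(q)$, is a homeomorphism from this real vector space of dimension $2\xi$ onto $ML$. For $q\ne0$,
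$$\inf_{\delta\text{ curve}}\big(i(\lambda(q),\delta)+i(\lambda(-q),\delta)\big)>0,\tag{2}$$
because the sum is at least the flat length of $\delta$. An embedded loop transverse to a measured foliation is a curve, and its transverse measure equals its intersection number with the foliation [FLP].

**(F5) Trees.** Our valuations satisfy $w(ab)=w(a)+w(b)$ and $w(a+b)\le\max(w(a),w(b))$. For a real valuation $w$ of a field $L$, the group $GL_2(L)$ acts on an $\mathbb R$-tree with a base point $o$ such that
$$\operatorname{dist}(o,Mo)=2\max_{j,k}w(M_{jk})-w(\det M).$$
An element $M\in SL_2(L)$ has translation length $2\max(0,w(\operatorname{tr}M))$ [MSh]. By Skora's theorem [S], a free action of a closed hyperbolic surface group on an $\mathbb R$-tree has length function $i(\mu,\cdot)$ for some $\mu\in ML$.

**(F6) Curve complexes** (Ivanov, Korkmaz, Luo; see [L]). The surfaces $\Sigma_{1,2}$ and $\Sigma_{2,0}$ are double covers of $\Sigma_{0,5}$ and $\Sigma_{0,6}$. They are branched at four, respectively six, punctures, which are filled in upstairs. Projection $\gamma\mapsto\bar\gamma$ is an isomorphism of curve complexes.

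On these two covers, let $e(\gamma)$ be the degree of $\gamma\to\bar\gamma$. It is $2$ for separating curves and $1$ otherwise, and
$$i(\alpha,\beta)=\tfrac12e(\alpha)e(\beta)\,i(\bar\alpha,\bar\beta).$$
On all other surfaces put $e\equiv1$.

For $\xi\ge2$, every isomorphism $\psi:\mathcal C(\Sigma)\to\mathcal C(\Sigma')$ of curve complexes has one of the following types, for suitable choices of covering maps.

* **(I)** $\psi$ is induced by a homeomorphism.
* **(II)** $\Sigma$ is a double cover of the sphere $\Sigma'$, and $\psi$ is the projection.
* **(III)** $\Sigma'$ is a double cover of the sphere $\Sigma$, and $\psi^{-1}$ is the projection.
* **(IV)** Both are double covers of $\Sigma_{0,5}$, with different unbranched punctures, and $\psi$ commutes with the projections.

For $\xi\ge2$, the only nontrivial mapping classes fixing every curve are the hyperelliptic involutions of $\Sigma_{1,2}$ and $\Sigma_{2,0}$. The first exchanges the two punctures.

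## 3. Valuations on an arbitrary fibre

For $\lambda\in ML$ define
$$v_\lambda\Big(\sum a_\Gamma t_\Gamma\Big)=\max\{i(\lambda,\Gamma):a_\Gamma\ne0\}.$$
For a fixed nonzero element of $A$, this is a continuous function of $\lambda$. We must check that specializing $\tau$ and $p$ does not kill leading terms. The smoothing idea is D. Thurston's [T]. That $A$ is a domain is also proved in [FKL].

**Lemma 1.** *Each $v_\lambda$ is a valuation, so $A$ is a domain. If $n=0$, then $t_\gamma\notin K$ for every $\gamma\ne1$ in $\pi_1\Sigma$.*

*Proof.* Call $q$ *generic* if it has a pole at every puncture, only simple zeros, and no vertical saddle connection or closed vertical leaf. Generic differentials are dense. Indeed, the relevant line bundle has degree $4g-4+n\ge2g$, so it has no base points. Now apply Bertini's theorem and rotate $q$. Fix a generic $q$ and put $\lambda=\lambda(q)$.

*Step 1. Every curve, and every nontrivial loop if $n=0$, is homotopic to an immersed loop transverse to the vertical foliation.*

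Take an axis of the loop in the CAT(0) metric completion of the flat universal cover. If the axis misses the singularities, it is transverse. Otherwise it is a chain of non-vertical saddle connections.

At a zero, both angles are at least $\pi$, so each contains a vertical direction. There are three vertical directions, so one of the angles contains exactly one.

At a puncture, the link is a line, and the peripheral element translates it by $\pi$. The angle of the axis is at least $\pi$. If it were larger, the axis would cross its peripheral translate, which is impossible for a simple loop. So the angle equals $\pi$ and contains exactly one vertical direction.

In both cases, push the path off the singularity across that single vertical prong. This can be done transversally to the foliation.

*Step 2.* Take finitely many transverse loops in general position, of total transverse measure $m$. At each crossing, one smoothing stays transverse and preserves the measure. The other can be drawn with strictly smaller measure.

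By (F4), the smoothing that is transverse everywhere has no contractible or peripheral component. It is a multicurve $\Gamma$ with $i(\lambda,\Gamma)=m$. By (F1), the product of the traces is $\pm t_\Gamma$ plus terms of smaller $v_\lambda$.

This proves the last assertion of the lemma. It also gives $v_\lambda(t_\Gamma t_{\Gamma'})=i(\lambda,\Gamma)+i(\lambda,\Gamma')$ for all multicurves $\Gamma,\Gamma'$.

*Step 3. If $\Gamma\ne\Gamma'$, the closed set where $i(\cdot,\Gamma)=i(\cdot,\Gamma')$ has empty interior.*

Otherwise it contains an open cone $U$. Choose a curve $\delta\in U$ that meets every curve of $\mathcal S$. A high power of the Dehn twist about $\delta$ carries $\mathcal S$ into $U$. The image of $\mathcal S$ still determines laminations, so $\Gamma=\Gamma'$.

*Step 4.* Let $a,b\in A$ be nonzero. For a dense set of generic $q$, both $a$ and $b$ have a unique term of largest $v_{\lambda(q)}$. For these, Step 2 gives $v_\lambda(ab)=v_\lambda(a)+v_\lambda(b)$. By continuity this holds for all $\lambda$. ∎

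Let $O(\lambda_1,\dots,\lambda_k)$ be the subalgebra on which all $v_{\lambda_j}\le0$. It is spanned by the multicurves having zero intersection with all $\lambda_j$.

This subalgebra is *algebraically closed in $A$*. Indeed, if $v_{\lambda_j}(a)>0$, the nonzero terms of a polynomial in $a$ with coefficients in it have distinct valuations. So a strict inclusion between two such subalgebras strictly increases the transcendence degree over $K$.

**Lemma 2.**

* (a) *For $k\ge0$ distinct disjoint curves, $\operatorname{trdeg}O(\gamma_1,\dots,\gamma_k)=2\xi-k$.*
* (b) *If $\xi\ge2$ and the curves $\alpha,\beta$ intersect, then $\operatorname{trdeg}O(\alpha,\beta)\le2\xi-3$.*
* (c) *If $\xi\ge2$, $\lambda\ne0$ and $\operatorname{trdeg}O(\lambda)\ge2\xi-1$, then $\lambda$ is a weighted curve.*

*Proof.* (a) Fix finitely many elements of $A$. Their monomials of degree at most $N$ have $v_\eta=O(N)$ for all $\eta\in\mathcal S$. They therefore span a space of dimension $O(N^{2\xi})$, so $\operatorname{trdeg}A\le2\xi$.

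Complete the given curves to a pants decomposition $P$. Then $O(P)$ is a polynomial ring in $\xi$ variables. Removing the curves of $P$ one at a time gives $\xi$ strict inclusions ending in $A$. Each must raise the transcendence degree by exactly one.

(b) If $\alpha,\beta$ fill, then $O(\alpha,\beta)=K$. Otherwise let $\delta$ be a curve in the boundary of the subsurface they fill. Then $O(\alpha,\beta)\subset O(\alpha,\delta)$, and $t_\alpha$ shows that the inclusion is strict.

(c) Suppose $\lambda$ has a minimal component that is not a closed leaf. Its supporting subsurface contains intersecting curves $\alpha,\beta$, and $O(\lambda)\subset O(\alpha,\beta)$. This contradicts (b). So $\lambda$ is a weighted multicurve, and (a) applies. ∎

**Lemma 3.** *Let $L=\operatorname{Frac}A$. There is a representation $\rho:\pi_1\Sigma\to SL_2(\bar L)$ with $\operatorname{tr}\rho(\gamma)=t_\gamma$. It is irreducible on each pair of pants of a pants decomposition. If $n\ge1$, it can be chosen with values in $SL_2(L)$.*

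*Proof.* This is the usual tautological representation. We give an argument valid in all characteristics. If $a,b,ab$ are the boundary loops of a pair of pants, then
$$t_{[a,b]}-2=t_a^2+t_b^2+t_{ab}^2-t_at_bt_{ab}-4.$$
This is nonzero by (F1), since some curve occurs exactly once among the three boundary components.

Extend $t$ linearly to $L[\pi_1\Sigma]$, and let $H$ be the quotient by the radical of the form $t(xy)$. In $H$ we have $\gamma+\gamma^{-1}=t_\gamma$. So inversion induces an anti-involution $\bar x=t(x)-x$. The norm $x\bar x$ is scalar and multiplicative, with nondegenerate polar form $t(x\bar y)$.

Thus $H$ is an associative composition algebra. It is noncommutative because $t_{[a,b]}\ne2$. It is therefore a quaternion algebra with reduced trace $t$ [SV, Ch. 1]. Splitting it over $\bar L$ gives $\rho$, and $t_{[a,b]}\ne2$ gives irreducibility.

If $n\ge1$, take $a=c_1$. This is a non-scalar root in $H$ of $Z^2-\tau_1Z+1$, which factors over $K$. So $H$ has zero divisors and splits over $L$. ∎

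## 4. A dominant morphism induces an isomorphism of curve complexes

From now on $\varphi:A\to A'=A(\Sigma',\tau')$ is an injective $K$-algebra homomorphism. By Lemma 1 this is the same as a dominant morphism $f$. Primes refer to $\Sigma'$.

**Proposition 4.** *There is a continuous map $F:ML'\to ML$ such that*
$$v_\lambda(\varphi(t_\gamma))\le i(F(\lambda),\gamma)$$
*for all $\lambda\in ML'$ and all curves $\gamma$. It sends curves to weighted multicurves, possibly empty. In particular $\varphi(O(F(\lambda)))\subset O'(\lambda)$.*

*Proof.* Extend $w_\lambda=v_\lambda\circ\varphi$ to $L$, and let $\rho$ be as in Lemma 3.

*Case $n=0$.* Suppose $\lambda$ meets every curve of $\Sigma'$. Then $w_\lambda$ is positive on $A\setminus K$, so $w_\lambda(t_\gamma)>0$ for all $\gamma\ne1$ by Lemma 1. Extend $w_\lambda$ to $\bar L$. The resulting action of $\pi_1\Sigma$ on the tree is free. By (F5) there is a lamination $F(\lambda)$ with $w_\lambda(t_\gamma)=i(F(\lambda),\gamma)$.

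Such $\lambda$ are dense. By the closed embedding in (F2), the same equation defines a continuous $F$ on all of $ML'$. If $\lambda$ is a curve, then $F(\lambda)$ has integral intersection numbers, so it is a weighted multicurve.

*Case $n\ge1$.* Fix an ideal triangulation of $\Sigma$ and lift it to the universal cover. By rational canonical form, each $\rho(c_i)$ is conjugate in $GL_2(L)$ into $SL_2(K)$. So we can assign to the ideal vertices $x$, equivariantly, cosets $g_xSL_2(K)\subset GL_2(L)$. This choice is independent of $\lambda$.

Give an edge $xy$ the weight $\operatorname{dist}(g_xo,g_yo)$, measured in the tree of $w_\lambda$. By (F5) the weights are continuous and homogeneous in $\lambda$. They satisfy the triangle inequalities. They are therefore the normal coordinates of a measured lamination together with weighted peripheral loops. Discard the peripheral loops and call the result $F(\lambda)$. This map is continuous and homogeneous.

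By density it suffices to prove the inequality when $\lambda$ is twice a curve. Then the weights are even integers, so they describe an embedded normal $1$-manifold $\Gamma$. In a lifted triangle $xyz$, the normal arcs correspond to the unit segments of the tripod spanned by $g_xo,g_yo,g_zo$. The regions between the arcs correspond to the endpoints of these segments, compatibly across edges.

We obtain an equivariant map from the complementary regions of the lift of $\Gamma$ to the tree. Adjacent regions go to points at distance $1$. Hence $\rho(\gamma)$ has translation length at most $i(\Gamma,\gamma)$, and the inequality follows from (F5). ∎

**Proposition 5.** *We have $\xi'=\xi$. Every nonzero $\mu\in ML$ has a positive multiple of the form $F(\lambda)$ with $\lambda\ne0$.*

*Proof.* Let $q\ne0$ be a quadratic differential on $\Sigma'$. We claim that $F(\lambda(q))$ and $F(\lambda(-q))$ are never of the form $a_+\mu$ and $a_-\mu$ with $a_\pm\ge0$.

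Suppose they are. By (F3) choose a curve $\gamma$ with $i(\mu,\gamma)<\epsilon$. The element $\varphi(t_\gamma)$ is not constant, so its expansion involves a nonempty multicurve. Let $\delta$ be a component of it. Then
$$i(\lambda(\pm q),\delta)\le v_{\lambda(\pm q)}(\varphi(t_\gamma))\le a_\pm\epsilon .$$
For small $\epsilon$ this contradicts (2), which proves the claim.

In particular $F(\lambda(q))\ne0$. So $q\mapsto[F(\lambda(q))]$ is a continuous map
$$S^{2\xi'-1}\longrightarrow PML\cong S^{2\xi-1}$$
that takes different values at every pair of antipodal points. By the Borsuk–Ulam theorem, its image cannot be embedded in $\mathbb R^{2\xi'-1}$.

Injectivity of $\varphi$ and Lemma 2(a) give $\xi\le\xi'$. Hence $\xi=\xi'$ and the map is onto. ∎

This proves the first assertion of Theorem A. **From now on $\xi\ge2$.**

**Proposition 6.** *There is an isomorphism $\psi:\mathcal C(\Sigma)\to\mathcal C(\Sigma')$ such that, for every curve $\gamma$, the element $\varphi(t_\gamma)$ is a nonconstant polynomial in $t_{\psi\gamma}$.*

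*Proof.* By Propositions 4 and 5, $\varphi(O(\gamma))\subset O'(\lambda)$ for some $\lambda\ne0$. By Lemma 2(a,c), $\lambda$ is a multiple of a curve, which we call $\psi\gamma$. The algebra $\varphi^{-1}(O'(\psi\gamma))$ contains $O(\gamma)$ and has transcendence degree at most $2\xi-1$. Since $O(\gamma)$ is algebraically closed in $A$,
$$\varphi^{-1}(O'(\psi\gamma))=O(\gamma).$$
By Lemma 2, distinct curves have distinct algebras $O(\gamma)$. So $\psi$ is injective.

If $\alpha\neq\beta$ are disjoint, then $O'(\psi\alpha,\psi\beta)$ has transcendence degree at least $2\xi-2$. By Lemma 2(b), $\psi\alpha$ and $\psi\beta$ are disjoint. Thus $\psi$ maps each pants decomposition $P$ to a pants decomposition, and $\varphi(O(P))\subset O'(\psi P)$.

Take two pants decompositions whose only common curve is $\gamma$. Then (F1) gives $\varphi(t_\gamma)\in K[t_{\psi\gamma}]$, and this element is nonconstant by injectivity.

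If $\psi\alpha,\psi\beta$ are disjoint, then $\varphi(t_\alpha)\in O'(\psi\beta)$. So $t_\alpha\in O(\beta)$, and $\alpha,\beta$ are disjoint.

Finally, let $\delta$ be a curve of $\Sigma'$. Choose a pants decomposition $P$ containing the support of $F(\delta)$. Then $\varphi(O(P))\subset O'(\delta)$, so $\delta$ is disjoint from $\psi P$. Hence $\delta\in\psi P$, and $\psi$ is onto. ∎

## 5. Chebyshev polynomials

Cut $\Sigma$ along $\xi-1$ distinct disjoint curves, and let $R$ be the polynomial ring in their traces. Exactly one component $W$ is not a pair of pants. We call it a *piece*. It is a one-holed torus or a four-holed sphere.

The curves of $W$ that are not boundary-parallel are indexed by primitive vectors of $\mathbb Z^2$ up to sign. Their intersection number is $|\det|$ on the torus and $2|\det|$ on the sphere. Call two of them *neighbours* if $|\det|=1$. We use the same letter for a curve $x$ of $W$ and for the function $t_x$ (torus case) or $-t_x$ (sphere case).

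Neighbours $x,y$ have two common neighbours $z,z^*$. The classical Fricke relations read
$$xy=z+z^*+C_z,\qquad zz^*=x^2+y^2+C_xx+C_yy+D.\tag{3}$$
The coefficients lie in $R$, and $C_x$ depends only on the vector of $x$ modulo $2$.

* On a torus with boundary trace $k$, all $C_x=0$ and $D=-k-2$.
* On a sphere with boundary traces $k_1,\dots,k_4$, we have $D=\sum k_i^2+\prod k_i-4$. If $x$ separates holes $1,2$ from holes $3,4$, then $C_x=k_1k_2+k_3k_4$.

**Lemma 7.** *Let $x=(1,0)$, $y_j=(j,1)$ and $C_j=C_{y_j}$. There are $\zeta,\omega\in\bar L$, with $x=\zeta+\zeta^{-1}$ and $\omega$ transcendental over $L_0=\operatorname{Frac}(R)(\zeta)$, such that*
$$y_j=\zeta^j\omega+b_j+\Delta\zeta^{-j}\omega^{-1},\qquad b_j=\frac{C_{j+1}x+2C_j}{x^2-4},\qquad\Delta\in L_0 .$$
*If all $C$ vanish, then $\Delta=(x^2+D)/(x^2-4)$. For $m\ge1$, the curve $(j,m)$ is a Laurent polynomial in $\omega$ over $L_0$ with leading term $\zeta^j\omega^m$.*

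*Proof.* By (3), $y_{j+1}+y_{j-1}=xy_j-C_{j+1}$. The $2$-periodic sequence $b_j$ solves this recurrence, so $y_j=\zeta^j\omega+b_j+\zeta^{-j}\omega^*$ for some $\omega,\omega^*$. Also by (3),
$$y_0^2+y_1^2-xy_0y_1+C_0y_0+C_1y_1+x^2+C_xx+D=0.$$
On substituting, the terms linear in $\omega,\omega^*$ cancel, and the quadratic part is $-(x^2-4)\omega\omega^*$. So $\Delta=\omega\omega^*$ lies in $L_0$, and it has the stated value when all $C$ vanish.

Since $y_0\notin O(x)\supset R[x]$, the element $y_0$ is transcendental over $L_0$. After replacing $\zeta$ by $\zeta^{-1}$ if necessary, $\omega$ is nonzero, and it is then transcendental.

For $m\ge2$, write $(j,m)$ as a sum of two neighbours with positive second coordinates. The last claim follows from (3) by induction on $m$. ∎

Define the monic polynomials $T_d$ by $T_d(\zeta+\zeta^{-1})=\zeta^d+\zeta^{-d}$ for $d\ge1$. Then $T_a\circ T_b=T_{ab}$, and $T_p(Z)=Z^p$ in characteristic $p>0$.

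The isomorphism $\psi$ matches the curves of each piece $W$ with those of a piece $W'$, and $\varphi(R)\subset R'$. Let $d_\gamma$ be the degree of the polynomial in Proposition 6.

**Lemma 8.** *In every piece, $\varphi(x)=\varepsilon_xT_{d_x}(\psi x)$ with $\varepsilon_x=\pm1$. For $x,y,z,z^*$ as in (3) we have $\varepsilon_x\varepsilon_y=\varepsilon_z=\varepsilon_{z^*}$, and hence*
$$T_{d_x}(\psi x)T_{d_y}(\psi y)-T_{d_z}(\psi z)-T_{d_{z^*}}(\psi z^*)=\varepsilon_z\varphi(C_z)\in R'.\tag{4}$$
*There is a constant $N$ such that, for all curves $\gamma$,*
$$d_\gamma=N\,e(\gamma)/e(\psi\gamma).\tag{5}$$

*Proof.* Let $\varepsilon_x\in K^\times$ be the leading coefficient of $\varphi(x)$ as a polynomial in $\psi x$. Apply Lemma 7 to $W'$ and the curve $\psi x$. Then $\varphi(x)\in L_0$. The element $\varphi(y)$ has a leading term $\varepsilon_y\zeta^{j_y}\omega^{m_y}$, where $m_y\ge1$ is a fixed multiple of $d_y\,i(\psi x,\psi y)$. The same holds for $z$ and $z^*$.

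The second relation in (3) gives $m_z+m_{z^*}=2m_y$. If $m_z\ne m_{z^*}$, the first relation gives $\max(m_z,m_{z^*})=m_y$, which is impossible. So $m_y=m_z=m_{z^*}$, and
$$\varphi(x)\,\varepsilon_y\zeta^{j_y}=\varepsilon_z\zeta^{j_z}+\varepsilon_{z^*}\zeta^{j_{z^*}} .$$
Thus $\varphi(x)$ is a nonconstant polynomial in $\zeta+\zeta^{-1}$ that has at most two terms as a Laurent polynomial in $\zeta$. It must equal $\varepsilon_x(\zeta^{d_x}+\zeta^{-d_x})$, and $\varepsilon_x\varepsilon_y=\varepsilon_z=\varepsilon_{z^*}$. By symmetry $\varepsilon_x\varepsilon_z=\varepsilon_y$, so $\varepsilon_x^2=1$.

By (F6), $\psi$ multiplies $i(\alpha,\beta)/(e(\alpha)e(\beta))$ by a constant. So $m_y=m_z$ says that $d_\gamma e(\psi\gamma)/e(\gamma)$ takes the same value on the neighbours $y$ and $z$.

It remains to join any two curves by a chain of neighbours, in varying pieces. Two curves of a pants decomposition that are adjacent to a common pair of pants have a common neighbour, as one sees in a five-holed sphere or a two-holed torus. The dual graph of a pants decomposition is connected, and so is the curve complex. This gives the chain and proves (5). ∎

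**Lemma 9.** *Let $W$ be a piece.*

* (a) *If $W$ is a four-holed sphere and all $C$ vanish, then three of its holes are punctures of trace $0$.*
* (b) *Let $N\ge1$ be an integer with prime-to-$p$ part $M$, where $M=N$ if $p=0$. Suppose that*
$$r_N=T_N(x)T_N(y)-T_N(z)-T_N(z^*)$$
*lies in $R$ for all neighbours $x,y$. Then either $M=1$, or $M=2$ and all $C$ vanish. If $r_N$ is always $0$, then $M=1$ and all $C$ vanish.*

*Proof.* (a) Since $\xi\ge2$, some hole is a curve, say the fourth, so $k_4$ is a variable of $R$. If this curve is also the third hole, then $k_1k_2+k_4^2\ne0$, contrary to assumption. So it occurs only once. The coefficients of $k_4$ in the three $C$'s are then $k_1,k_2,k_3$, and these must vanish.

It follows that $D\notin K$ in any piece where all $C$ vanish.

(b) We have $r_N=r_M^{N/M}$. Take $(y,z,z^*)=(y_0,y_1,y_{-1})$ in Lemma 7. Then $r_M$ contains no positive power of $\omega$. Note that $T_M(Z)=Z^M-MZ^{M-2}+\cdots$ for $M\ge2$.

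If $M\ge2$, the coefficient of $\omega^{M-1}$ gives $T_M(x)b_0=T_{M-1}(x)b_1$, that is,
$$T_M(x)(C_1x+2C_0)=T_{M-1}(x)(C_0x+2C_1).$$
The coefficients of $x^{M+1}$ and $x^M$ give $C_1=0$ and then $C_0=0$. Since $x$ was arbitrary, all $C$ vanish.

If $M\ge3$, the coefficient of $\omega^{M-2}$ now gives
$$M(\Delta-1)\big(T_M(x)-T_{M-2}(x)\big)=0.$$
So $\Delta=1$ and $D=-4$, contradicting $D\notin K$.

Finally, $r_1=C_z$. If $M=2$, then $p\ne2$, and (3) gives $r_2=2D+8\ne0$. This proves the last assertion. ∎

## 6. Isomorphisms

*Proof of Theorem B.* Let $\varphi$ be an isomorphism. Proposition 6, applied to $\varphi$ and $\varphi^{-1}$, shows that all $d_\gamma=1$. By (5), $e(\gamma)/e(\psi\gamma)$ is constant, which excludes types (II)–(IV). After composing with a geometric isomorphism, we may assume that $\Sigma'=\Sigma$ and $\varphi(t_\gamma)=\varepsilon_\gamma t_\gamma$ for all curves.

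Let $\Omega$ be an algebraic closure of $\operatorname{Frac}A'$. Lemma 3 gives representations $\rho,\rho':\pi_1\Sigma\to SL_2(\Omega)$ with characters $\varphi(t_\gamma)$ and $t_\gamma$. We show that their projections $\bar\rho,\bar\rho'$ to $PGL_2(\Omega)$ are conjugate. Fix a pants decomposition $P$. If $\Sigma=\Sigma_{1,2}$, choose it to contain a separating curve.

*Step 1. We may assume that $\bar\rho,\bar\rho'$ are conjugate on each piece $W$ obtained by omitting one curve of $P$.*

Take mutual neighbours $x,y,z$ in $W$. Since $\varepsilon_x\varepsilon_y\varepsilon_z=1$, some $\chi:\pi_1W\to\{\pm1\}$ agrees with $\varepsilon$ on them. So $\chi\rho$ and $\rho'$ have the same traces on $x,y,z$. On a torus these three traces determine the character.

On a sphere we must also compare the boundary traces $k_i$ of $\chi\rho$ and $k_i'$ of $\rho'$. At a puncture both are constants. At a curve, $k_i=\pm k_i'$ and $k_i'$ is a variable. By (4),
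$$k_1k_2+k_3k_4=k'_1k'_2+k'_3k'_4,$$
and likewise for the other two pairings. Let the fourth hole be a curve. Changing the sign of $\chi$ on all four holes if necessary, we may assume $k_4=k_4'$.

If we can choose this curve to occur only once among the holes, comparing coefficients of $k_4'$ gives $k_i=k_i'$ for all $i$.

Otherwise every boundary curve occurs twice, and we may assume $k_3'=k_4'$. The three equations then give
$$k_3=k_3',\qquad k_1k_2=k_1'k_2',\qquad k_1+k_2=k_1'+k_2'.$$
So $\{k_1,k_2\}=\{k_1',k_2'\}$. If holes $1,2$ are the same curve, we are done. If they are punctures, then $\Sigma=\Sigma_{1,2}$ and $W$ is the only four-holed sphere under consideration. Composing $\varphi$ with the hyperelliptic involution if necessary, we get $k_1=k_1'$ and $k_2=k_2'$.

Thus $\chi\rho$ and $\rho'$ have the same character on $\pi_1W$. They are irreducible by Lemma 3, hence conjugate.

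*Step 2. Gluing.* Call the components of the complement of the lift of $P$ to the universal cover *tiles*. Let $G_v$ be the stabilizer of a tile $v$. By Step 1, for adjacent tiles $v,w$ there is one element conjugating $\bar\rho'$ to $\bar\rho$ on both $G_v$ and $G_w$.

Call a pair of pants, and its tiles, *inner* if it contains at most one puncture. For an inner tile, $\bar\rho'(G_v)$ has trivial centralizer. Indeed, a centralizing element conjugates $\rho'|_{G_v}$ to its twist by a sign character. Two boundary loops generate $G_v$ and have nonzero trace, so this character is trivial, and Schur's lemma applies. Hence each inner tile has a unique conjugating element $g_v$, and adjacent inner tiles have the same one.

Since $\xi\ge2$, the inner pants form a nonempty connected subsurface $\Sigma^\circ$. Every other pair of pants is attached to it along a single curve. So $g_v=g$ is constant on a connected lift of $\Sigma^\circ$.

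Uniqueness gives $g_{\gamma v}=\bar\rho(\gamma)g_v\bar\rho'(\gamma)^{-1}$. Therefore $g$ conjugates $\bar\rho'$ to $\bar\rho$ on $\pi_1\Sigma^\circ$. It also does so on the stabilizers of the adjacent tiles. These groups generate $\pi_1\Sigma$.

It follows that $\rho=\chi\cdot g\rho'g^{-1}$ for a sign character $\chi$ of $\pi_1\Sigma$. Thus $\varphi(t_\gamma)=\chi(\gamma)t_\gamma$ for all loops, including peripheral ones, and $\varphi$ is geometric.

Statement 1 follows because the only constraint on the signs $\chi(c_i)$ is that their product is $1$. For statement 2, suppose that $(\chi,h)$ acts trivially. By (F1), $h$ fixes every curve and $\chi$ is trivial on curves. Curves generate $H_1(\Sigma;\mathbb Z/2)$ when $\xi\ge2$, so $\chi=1$. Now apply (F6). ∎

*Proof of Corollary D.* Let $K$ be an algebraic closure of the fraction field of $B[t_{c_1},\dots,t_{c_n}]$, and put $\tau_i=t_{c_i}$. By (F1), the total character ring embeds in $A(\Sigma,\tau)$, and the automorphism extends $K$-linearly. By Theorem B it is given by a pair $(\chi,h)$ with $\tau_i=\chi(c_i)\tau_{h(i)}$. The $\tau_i$ are independent variables, so $h(i)=i$ and $\chi(c_i)=1$. ∎

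## 7. The classification

### Construction of the sporadic morphisms

For $E_1,E_2,E_3$ we construct a homomorphism between domains of the same dimension whose target is integral over its image. Such a homomorphism is injective.

**$E_1$ and $E_2$.** Take the representation of Lemma 3 on the punctured sphere, with trace $0$ at the branch punctures. Restrict it to the unfilled double cover. By Cayley–Hamilton, the loops over the branch punctures map to $-I$. Their number is even, so some sign character is $-1$ on them and $+1$ on the other punctures. After twisting by it, the representation extends over the branch points.

Its traces define a homomorphism with $t_\gamma\mapsto\pm T_{e(\gamma)}(t_{\bar\gamma})$ for every curve $\gamma$. It has type (II) with $N=1$.

**$E_3$.** Write $\pi_1\Sigma_{1,2}=\langle a,b,c\rangle$, with $a$ a nonseparating curve and peripheral loops $ac$ and $abcb^{-1}$. Following [FW], put
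$$(x_{12},x_{23},x_{34},x_{13},x_{24},x_{14})=(t_a,t_b,t_c,t_{ab},t_{bc},t_{abc}).$$
These generate $A(\Sigma_{1,2},\tau)$. The Fricke relations for a free group of rank three are
$$\tau_1+\tau_2=x_{12}x_{34}-x_{13}x_{24}+x_{14}x_{23},$$
$$\tau_1\tau_2+4=\sum_{i<j}x_{ij}^2-\sum_{i<j<k}x_{ij}x_{jk}x_{ik}+x_{12}x_{23}x_{34}x_{14}.$$
For $\tau=(u,-u)$ the first is the Plücker relation. So there are vectors $v_1,\dots,v_4\in L^2$ with $\det(v_i,v_j)=x_{ij}$ for $i<j$.

Put $U_i(w)=\det(v_i,w)v_i$ and $M_i=I-U_i\in SL_2(L)$. Then
$$\operatorname{tr}(U_{i_1}\cdots U_{i_k})=\det(v_{i_1},v_{i_2})\cdots\det(v_{i_k},v_{i_1}).$$
So the trace of every word in the $M_i^{\pm1}$ is a polynomial in the $x_{ij}$. In particular,
$$\operatorname{tr}M_i=2,\qquad\operatorname{tr}M_iM_j=2-x_{ij}^2,\qquad\operatorname{tr}M_1M_2M_3M_4=2-(\tau_1\tau_2+4)=u^2-2.$$
The representation $c_i\mapsto M_i$ ($1\le i\le4$) of $\pi_1\Sigma_{0,5}$ defines $E_3$. The image contains all $x_{ij}^2$, which gives integrality. Since $t_{c_1c_2}\mapsto-T_2(t_a)$, the map has type (III) with $N=2$.

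**$E_4$.** If $p=2$, the image of $E_2^*$ contains $t_\delta^2$ for every curve $\delta$ of $\Sigma_{0,6}$. So the Frobenius morphism of $X_{0,6}(0,\dots,0)$ factors as $E_4\circ E_2$. The map $E_4$ is dominant and has type (III) with $N=2$.

### Proof of Theorem A

For a curve $\delta$ of $\Sigma'$ put $d(\delta)=d_{\psi^{-1}\delta}$. By Lemma 8, $\varphi(A)$ is generated by the elements $T_{d(\delta)}(t_\delta)$. So two dominant morphisms with the same source and the same function $d$ differ by an isomorphism of their targets. That isomorphism is geometric by Theorem B. It therefore suffices to match $d$ with the function of a composition of the listed morphisms.

If $p>0$ divides all values of $d$, then $\varphi(A)$ lies in the algebra generated by the $t_\delta^p$. Then $f$ factors through Frobenius, with $d$ replaced by $d/p$. By induction we may assume that some value of $d$ is nonzero in $K$. We treat the four types in (F6).

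In the double covers, projection preserves the neighbour relation between a one-holed torus and its quotient, a disc with three branch punctures. So whenever $d$ is constant on such a piece, (4) supplies the hypothesis of Lemma 9(b).

**Type (I).** Here $d\equiv N$, and $N\ne0$ in $K$. If $N=1$, then $\varphi$ is onto and Theorem B applies.

If $N>1$, then (4) and Lemma 9 give $N=2$. They also show that every four-holed sphere piece of $\Sigma'$ has three punctures of trace $0$. Every surface with $\xi\ge2$ other than $\Sigma_{0,5}$ has a four-holed sphere piece with at most two punctures. So the source is $X_{0,5}(0,\dots,0)$. The composition $E_3\circ E_1$ with $u=0$ has this source and has $d\equiv2$.

**Type (II).** Here $d_\gamma=Ne(\gamma)$, where $N$ is an integer that is nonzero in $K$. Let $W\subset\Sigma$ be a one-holed torus. The right side of (4) is zero. By Lemma 9 for $W'$, we get $N=1$, and the three branch punctures in $W'$ have trace $0$. Varying $W$ shows that all branch punctures have trace $0$. So $d$ is the function of $E_1$ or $E_2$.

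**Type (III).** Here $d(\delta)=N/e(\delta)$, where $N$ is even and $N/2\ne0$ in $K$. Apply Lemma 9(b) to a one-holed torus $W'$. If $p\ne2$, then $M=N$, so $N=2$. If $p=2$, then $M=N/2$ is odd, so again $N=2$.

Suppose $\Sigma'=\Sigma_{2,0}$. If $p\ne2$, then $f\circ E_2$ is a morphism of type (I) for $\Sigma_{0,6}$ with $d\equiv2$, which we have excluded. So $p=2$, and $d$ is the function of $E_4$.

Suppose $\Sigma'=\Sigma_{1,2}$. Let $W'$ be the complement of a nonseparating curve with trace $k$. Its boundary traces are $k,k,\tau_1',\tau_2'$. Let $x=(1,0)$ be a curve of $W'$ that separates $\Sigma'$. The curves $y_j=(j,1)$ are nonseparating, and the curves $x_\pm=(\pm1,2)$ are separating. All $C_{y_j}$ equal $C=k(\tau_1'+\tau_2')$. From (3) in $W'$,
$$x\,T_2(y_0)=x_++x_-+2C_x+Cy_0,\tag{6}$$
$$x\,x_+=T_2(y_0)+T_2(y_1)+C(y_0+y_1)+D+4.\tag{7}$$
By (F6), the projection of $x$ to $\Sigma_{0,5}$ meets those of $y_0$ and $x_+$ twice each. So $\psi^{-1}x$ is a neighbour of both $\psi^{-1}y_0$ and $\psi^{-1}x_+$.

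By (4), the right side of (6) involves only two curves of $W'$. By (F1) this forces $C=0$. So $\tau_1'+\tau_2'=0$, and $d$ is the function of $E_3$.

**Type (IV).** Label the punctures of $\Sigma_{0,5}$ so that $1$ is unbranched for $\Sigma$ and $5$ is unbranched for $\Sigma'$. By (5), the values of $d$ are $N/2$, $N$ and $2N$. So $N$ is even and $N/2\ne0$ in $K$.

First cut along the curves over a loop enclosing punctures $1,5$. Both $W$ and $W'$ are one-holed tori, with $d=N$, and the right side of (4) is zero. Lemma 9(b) gives $M=1$. Hence $p=2$ and $N=2$.

Next cut along the curves corresponding to a loop enclosing punctures $1,2$. Now $W$ is a one-holed torus, and $W'$ is the four-holed sphere considered in type (III), again with $d=2/e$. As before, (6) gives $C=0$, so $\tau_1'=\tau_2'$. Since the right side of (4) is zero, (7) gives
$$0=D+4=k^2(\tau_1')^2.$$
So $\tau'=(0,0)$.

In characteristic $2$, the map $E_3$ with $u=0$ has target $X_{0,5}(0,\dots,0)$. Follow it by the version of $E_1$ whose unbranched puncture is $1$. This composition has $d_\gamma=2e(\gamma)/e(\psi\gamma)$, as required. ∎

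### Proof of Corollary C

Let $p\ne2$, and factor a dominant endomorphism $f$ as in Theorem A. Geometric isomorphisms and Frobenius preserve the surface and the number of vanishing boundary traces.

It follows that no sporadic morphism can occur after $E_2$ or $E_3$ in a composition. Applying this to $f\circ f$ shows that neither occurs in $f$. Then $E_1$ cannot occur either, since it changes the surface. Finally, Frobenius commutes with geometric isomorphisms. ∎
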